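\documentclass[12pt,reqno]{amsart}
\usepackage{a4wide,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\E}{\mathcal E}
\newcommand{\Lie}{\mathcal L}
\newcommand{\mm}{\mathfrak m}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Localized black holes in $AdS_5\times S^5$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that type IIB supergravity has static black holes which are
asymptotic to $AdS_5\times S^5$ and whose horizon is a small
eight-sphere, localized at a point of $S^5$. Their horizon area exceeds
that of the product of a Schwarzschild--AdS black hole of the same mass
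with $S^5$. Such solutions were predicted in 1998 and found numerically
by Dias, Santos and Way in 2016.

We also obtain static solutions with any number of localized black
holes. They regularize point masses placed at stable critical points,
within a symmetry class, of a function of Kirchhoff--Routh type.
\end{abstract}

\maketitle

\section{Introduction and main results}

The equations
\begin{equation}\label{IIB}
\begin{cases}
\Ric_{\mathbf g}(X,X)=\frac14\langle\iota_XF_5,\iota_XF_5\rangle
\quad\text{for all vectors }X,\\
dF_5=0,\qquad F_5=*F_5,
\end{cases}
\end{equation}
for a Lorentzian metric $\mathbf g$ and a five-form $F_5$ in dimension
ten are those of type IIB supergravity when the other fields are trivial.
Let $g_S$ and $\nu$ be the metric and the volume form of the unit sphere
$S^5$. The ground state in the AdS/CFT correspondence is the solution
$AdS_5\times S^5$,
\[
\mathbf g_0=-V^2dt^2+d\rho^2+\sinh^2\!\rho\;g_{S^3}+g_S,\qquad
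V=\cosh\rho,\qquad F_5=4(\nu+*\nu).
\]
Its time slices are $\Sigma=\HH^4\times S^5$. The group $O(4)$ acts on
$\HH^4$, and we identify $S^5$ with the fixed set
$\{\rho=0\}\subset\Sigma$.

One gets black holes by replacing $AdS_5$ with the Schwarzschild--AdS
metric
\begin{equation}\label{SAdS}
-N^2dt^2+N^{-2}dR^2+R^2g_{S^3},\qquad N^2=1+R^2-\mm R^{-2}.
\end{equation}
Their horizon $S^3\times S^5$ is spread over the whole five-sphere. For
any static $O(4)$-invariant metric asymptotic to $\mathbf g_0$, let $N$
be the lapse and $R$ the radius of the $O(4)$-orbits. In agreement with
\eqref{SAdS} we define the mass by
\begin{equation}\label{mass}
\mm=\lim_{\rho\to\infty}\frac1{|S^5|}\int_{S^5}R^2(1+R^2-N^2)\,\nu .
\end{equation}

A very small black hole should instead look like a point mass. A point
mass can rest at any $z'\in S^5$. In the linearized theory it changes
$\mathbf g_{tt}$ at $z\in S^5$ by a multiple of a Green function
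$\mathcal G(z,z')\sim\operatorname{dist}(z,z')^{-7}$, defined precisely
in \eqref{green}. The interaction of masses $\mu_1,\dots,\mu_m>0$ is then
described by
\begin{equation}\label{KR}
\mathcal W(Z)=\sum_{i<j}\mu_i\mu_j\,\mathcal G(z_i,z_j),\qquad
Z=(z_1,\dots,z_m).
\end{equation}
This is the analogue of the Kirchhoff--Routh function of point vortices.

It was predicted in \cite{BDHM,PR}, see also \cite{Ho}, that \eqref{IIB}
has black holes with horizon $S^8$, localized on $S^5$, and that at small
mass they have more entropy than \eqref{SAdS}. The evidence has been of
two kinds. The first concerns deformations of \eqref{SAdS}. Hubeny and
Rangamani \cite{HR} found that it is unstable at small mass, and the
branches which bifurcate from it, still with horizon $S^3\times S^5$,
were computed in \cite{DSW1,CF}. The second is the numerical construction
of a single localized black hole by Dias, Santos and Way \cite{DSW2},
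which is the work closest to ours. We know of no proof that such a
solution exists.

Small black holes have been inserted into other backgrounds. For vacuum
Kaluza--Klein spaces there are formal matched expansions \cite{GK,DHMO}.
For the vacuum equations in four dimensions with positive cosmological
constant there are rigorous results, due to Hintz \cite{Hi} in the
dynamical case and to McCormick \cite{Mc} in the static case; see also
\cite{LR}. These do not involve a flux or an asymptotically
anti-de Sitter end.

Put $\ep_j=\mu_j^{1/7}\ep$. By a \emph{family of localized black holes}
with weights $\mu_j$ and centres $z_{j,\ep}\in S^5$ we mean solutions of
\eqref{IIB}, defined for all small $\ep>0$, with the following
properties.
\begin{enumerate}
\item[(i)] The solution is smooth and static on
$\R\times(\Sigma\setminus\bigcup_jB_j)$, where $B_j$ is the closed ball
of radius $4^{-1/7}\ep_j$ about $z_{j,\ep}$, and $\mathbf g$ is
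$O(4)$-invariant. At $\partial B_j$ the solution extends analytically
through a bifurcate Killing horizon, with surface gravity $7/(2\ep_j)$
and induced metric $\ep_j^2(g_{S^8}+O(\ep))$.
\item[(ii)] For $\rho\ge1$ the fields $\mathbf g$ and $F_5$ differ from
those of $AdS_5\times S^5$ by $O(\ep^7e^{-2\rho})$ in a static
orthonormal frame, together with two derivatives. The flux of $F_5$
through $S^5$ is unchanged.
\item[(iii)] The limit \eqref{mass} exists, and
$\mm=\frac{128}{315\pi}\,\ep^7\sum_j\mu_j+o(\ep^7)$.
\end{enumerate}

\begin{theorem}\label{th1}
Let $m\ge1$ and let $z_1,\dots,z_m$ be equally spaced on a great circle
of $S^5$. Then \eqref{IIB} has a family of localized black holes with
weights $\mu_j=1$ and centres $z_j$. For $m=1$ the solutions are
invariant under $SO(4)\times SO(5)$.
\end{theorem}

\begin{remark}
By (i), the total horizon area is comparable to $\ep^8$. By (iii), the
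product of \eqref{SAdS} with $S^5$ that has the same mass has area at
most $|S^3||S^5|\mm^{3/2}=O(\ep^{21/2})$. So the localized solutions
have the larger entropy, as predicted. We do not study their dynamical
stability.
\end{remark}

\begin{remark}
The rate in (ii) is the normalizable one. It excludes the terms of size
$1$, $e^{-\rho}$ and $\rho e^{-2\rho}$, which would represent sources in
the dual field theory.
\end{remark}

In Theorem \ref{th1} the centres are fixed by symmetry. In general they
are determined by $\mathcal W$. Let a closed subgroup
$\Gamma\subset O(6)$ act on $\{1,\dots,m\}$ with $\mu_{\gamma j}=\mu_j$,
and consider the manifold
\[
\mathcal C_\Gamma=\{Z\in(S^5)^m:\ z_i\ne z_j\text{ for }i\ne j,\quad
z_{\gamma j}=\gamma z_j\text{ for }\gamma\in\Gamma\}.
\]
The field $\nabla\mathcal W$ is tangent to it. We call a relatively
compact open set $\mathcal D\subset\mathcal C_\Gamma$ \emph{stable} if
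every continuous tangent field on $\overline{\mathcal D}$ that is
uniformly close enough to $\nabla\mathcal W$ has a zero in $\mathcal D$.
Small neighbourhoods of a nondegenerate critical point of
$\mathcal W|_{\mathcal C_\Gamma}$ are examples.

\begin{theorem}\label{th2}
If $\mathcal D$ is stable, then \eqref{IIB} has a family of localized
black holes with weights $\mu_j$ and centres $Z_\ep\in\mathcal D$.
\end{theorem}

The group $\Gamma$ serves to remove the rotations of $S^5$, under which
$\mathcal W$ is invariant. One reflection of a great circle is enough
for this, so that the mass ratios can be prescribed.

\begin{theorem}\label{th3}
For any $n\ge1$ and any $\mu_1,\dots,\mu_n>0$, \eqref{IIB} has a family
of $2n$ localized black holes with centres on a great circle, in which
each $\mu_j$ occurs twice as a weight.
\end{theorem}

We obtain these theorems from a Riemannian problem. We seek a static
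metric $g=N^2d\tau^2+g_\Sigma$ and a closed five-form $F$ on the slices
such that
\begin{equation}\label{E}
E_1(g,F):=2\Ric_g-16F^2+8|F|^2g=0,\qquad E_2(g,F):=d_g^*F=0,
\end{equation}
where $F^2(X,Y)=\langle\iota_XF,\iota_YF\rangle$. The background is
$(g_0,\nu)$, where $g_0=g_H+g_S$ is the metric of $\HH^5\times S^5$.

The scheme is the one by which Cao, Liu and Wei \cite{CLW} regularize
point vortices. Each singularity is replaced by an exact radial core
whose far field is a point source. The equation is solved modulo
translations of the cores, and the remaining obstruction is the gradient
of a Kirchhoff--Routh function. In \cite{CLW} each core has its own level
in the nonlinearity, which allows unequal strengths. Here each core has
its own period in $\tau$.

Two difficulties are particular to \eqref{E}. First, the spectrum of
$AdS_5\times S^5$, computed in \cite{KRN}, reaches the
Breitenlohner--Freedman bound \cite{BF}. The interval of weights on which
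one usually inverts the linearized operator, as in \cite{GL}, is
therefore empty. We choose a gauge in which all couplings act along $S^5$
only, and use the identity $(-\Delta-4)V^{-2}=4V^{-4}$. It gives an
inverse which loses a factor $V^2$, and this is exactly what the
quadratic terms gain. Second, we use DeTurck's gauge fixing, as in
\cite{HKW}, and must show that the gauge terms vanish. The maximum
principle of \cite{FLW} is for the vacuum equations. We use instead an
integral identity in which the flux has a favourable sign.

Section 2 sets up the approximate solutions, and Section 3 reduces the
problem to finite dimensions. The theorems are proved in Section 4. The
two model operators are analysed in the appendix.

\section{Approximate solutions}

We write $\Delta$ for the Laplace--Beltrami operator and
$\Delta_L=\nabla^*\nabla+\cdots$ for the Lichnerowicz Laplacian, which on
forms is the Hodge Laplacian. With $\beta k=\dv k-\frac12d\tr k$ we have
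\begin{equation}\label{DRic}
2D\Ric_g(k)=\Delta_Lk+\Lie_{(\beta k)^\sharp}g .
\end{equation}
A tensor field is called \emph{static} if it is invariant under
translation and reflection of $\tau$. Integrals of static quantities are
taken per unit length in $\tau$.

The core is the Ricci-flat Riemannian Schwarzschild metric
\[
g_c=N_c^2d\tau^2+\Psi^{4/7}|dy|^2,\quad \Psi=1+\tfrac14|y|^{-7},\quad
N_c=\frac{2-\Psi}{\Psi},\qquad y\in\R^9,\ |y|\ge4^{-1/7}.
\]
Its area radius $\sigma=|y|\Psi^{2/7}$ satisfies $N_c^2=1-\sigma^{-7}$.
If $\tau$ has period $4\pi/7$, then $g_c$ is analytic on
$M_c=\R^2\times S^8$, with $N_ce^{7i\tau/2}$ as a complex coordinate on
the first factor. The horizon is $\{N_c=0\}$. At infinity
\[
g_c=g_e+|y|^{-7}S+O(|y|^{-14}),\qquad g_e=d\tau^2+|dy|^2,\quad
S=-d\tau^2+\tfrac17|dy|^2,
\]
and $\beta_{g_e}(|y|^{-7}S)=0$.

Let $Z$ vary in a compact set of configurations of distinct points. All
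estimates will be uniform in $Z$. Fix a small $r_0<1/10$ such that the
balls of radius $5r_0$ about the $z_j$ in $\Sigma$ are disjoint. In the
$j$-th ball let $x\in\R^9$ be normal coordinates. We keep the letters
$g_e,S$ for the same expressions in $(\tau,x)$. Let $r_j$ be the distance
to $z_j$ and $r=\min(r_1,\dots,r_m,1)$.

The system \eqref{E} is invariant under
$(g,F)\mapsto(\lambda^2g,\lambda^4F)$. By \emph{core units} at $z_j$ we
mean that $(\tau,x)$ is divided by $\ep_j$, metrics by $\ep_j^2$, and
forms by $\ep_j^4$. Let $g_j$ be the metric that equals $g_c$ in these
units. Let $A_j=O(r_j)$ be the primitive of $\nu$ given by radial
integration from $z_j$. Fix a cutoff $\chi$ equal to $1$ on $[0,1]$ and
to $0$ on $[2,\infty)$, and put
\[
\chi_j=\chi(r_j/r_0),\qquad \eta_j=1-\chi(r_j/\ep_j).
\]
In the $j$-th ball, outside $B_j$, define
\begin{equation}\label{approx}
\begin{gathered}
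\bar g=g_e+\chi_j(g_j-g_e)+\eta_j(g_0-g_e),\qquad \bar F=d(\eta_jA_j),\\
\xi_0=\eta_j\bigl(\beta_{g_0}(\chi_j\ep_j^7r_j^{-7}S)\bigr)^\sharp .
\end{gathered}
\end{equation}
Elsewhere set $(\bar g,\bar F,\xi_0)=(g_0,\nu,0)$.

A field is \emph{admissible} if it is static and $O(4)$-invariant. Its
regularity at $\partial B_j$ is always understood on $M_c$, in core
units. Admissible fields do not depend on $\tau$, so the different
periods at different cores cause no conflict. Integration by parts
produces no terms at the horizons. For $\rho>0$, an admissible form
involves only $d\rho$ and covectors on $S^5$, because the isotropy group
$O(3)$ fixes no nonzero form of positive degree on $\R^3$.

Let $|u|_l(x)$ be the scale-invariant $C^{l,1/2}$ norm of $u$, that is
$|u|+r|\nabla u|+\cdots$, on the $\bar g$-ball of radius $r(x)/10$ about
$x$. Bounds $O(\cdot)$ on fields include these scaled derivatives. We say
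that an operator $P$ is $O(w)$ if $|Pu|_2\le Cwr^{-2}|u|_4$. Set
\[
\|u\|_*=\sup r^6V^2|u|_4,\qquad \|f\|_{**}=\sup r^8V^4|f|_2 .
\]

We look for $g=\bar g+k$ and $F=\bar F+da$ with $u=(k,a)$ admissible.
Using the metric $\bar g$, define
\[
\xi=\xi_0+\bigl(\beta k-16\langle\iota_{\,\cdot\,}\bar F,a\rangle
\bigr)^\sharp,\qquad \zeta=d^*a,
\]
and put
\[
\E(u)=(\E_1,\E_2)(u)=\bigl(E_1(g,F)-\Lie_\xi g,\ \
E_2(g,F)-\iota_\xi F+d\zeta\bigr).
\]
Write $\E(u)=\E(0)+Lu+Q(u)$, where $L=D\E(0)$. Let $L_0$ and $L_c$ be the
operators obtained in the same way from the data $(g_0,\nu,0)$ and
$(g_j,0,0)$. By \eqref{DRic}, $L_c(k,a)=(\Delta_Lk,\Delta_La)$.

\begin{lemma}\label{l21}
For small $\ep$ the following hold.
\begin{enumerate}
\item[(a)] $\E(0)=0$ for $r\ge2r_0$, while $\E_1(0)=O(\ep^7r^{-7})$ and
$\E_2(0)=O(\ep^7r^{-8})$. Hence $\|\E(0)\|_{**}\le C\ep^7$.
\item[(b)] For $r\le4r_0$, $L-L_c=O(r)+O(\ep^7)$, and the constant in
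$O(r)$ does not depend on $r_0$. For $r\ge\sqrt\ep$,
$L-L_0=O(\ep^7r^{-7})$, and $L=L_0$ for $r\ge2r_0$.
\item[(c)] If $\|u\|_*,\|u'\|_*\le\ep^{13/2}$, then
\[
\|Q(u)-Q(u')\|_{**}\le C\ep^{-6}(\|u\|_*+\|u'\|_*)\|u-u'\|_* .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Put $p=g_j-g_e$ and $q=g_0-g_e=O(r^2)$. Since $\beta_{g_e}(r^{-7}S)=0$,
we have $\xi_0=O(\ep^7r^{-6})$, so the gauge terms obey the bounds in
(a). For $r\le2\ep_j$ we have $\bar g=g_j+O(r^2)$ and $\bar F=O(1)$,
whence $E_1=O(1)$ and $E_2=O(\ep^{-1})$. For $2\ep_j\le r\le r_0$ we have
$p=O(\ep^7r^{-7})$, $\bar F=\nu$ and
\[
\Ric(g_e+p+q)=\Ric(g_e+p)+\Ric(g_e+q)+O(r^{-2}\cdot\ep^7r^{-7}\cdot r^2).
\]
As $g_j$ is Ricci-flat and $(g_0,\nu)$ solves \eqref{E}, (a) holds there.
For $r\ge r_0$ we have $\bar g=g_0+O(\ep^7)$.

The same bounds give (b), since every term of $L$ that contains $\bar F$
is $O(r)$. Finally, $\E$ is a smooth function of $u,\nabla u,\nabla^2u$,
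and its data are bounded after rescaling by $r$. Therefore
\[
|Q(u)-Q(u')|_2\le Cr^{-2}(|u|_4+|u'|_4)|u-u'|_4
\]
as long as $|u|_4$ and $|u'|_4$ are small. Since $r\ge c\ep$, (c)
follows.
\end{proof}

\section{The reduction}

By Proposition \ref{pA}, the decaying static kernel of $L_c$ consists of
the pairs $(K_e,0)$, $e\in\R^9$, which represent translations of the
core. The tensor $K_e$ is $O(4)$-invariant exactly when
$e\in T_{z_j}S^5$. Fix a radial function $\chi_c\ge0$, not identically
zero, with compact support in $\{4^{-1/7}<|y|<1\}$. As $K_e$ is analytic
and depends equivariantly on $e$,
\[
\int\chi_c\langle K_e,K_{e'}\rangle=c_*\langle e,e'\rangle,\qquad c_*>0 .
\]
For $b=(b_j)$ with $b_j\in T_{z_j}S^5$, let $T_b$ be the field that equals
$(\chi_cK_{b_j},0)$ in core units at $z_j$ and vanishes elsewhere. We
impose the conditions
\begin{equation}\label{orth}
\int\chi_c\langle k,K_e\rangle=0\quad\text{in core units at }z_j,\qquad
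e\in T_{z_j}S^5,\quad j=1,\dots,m.
\end{equation}

\begin{lemma}\label{l31}
Let $r_0$, and then $\ep$, be small. If $u$ is admissible,
$\|u\|_*<\infty$, \eqref{orth} holds and $Lu=f+T_b$, then
\[
\|u\|_*+\ep^6|b|\le C\|f\|_{**}.
\]
\end{lemma}

\begin{proof}
On $M_c$ consider the problem $L_cu=f+T_b$ with \eqref{orth}, for
$u=O(\sigma^{-6})$ and $f=O(\sigma^{-8})$. It has index zero by
Proposition \ref{pA}. If $f=0$, pairing with $K_b$ gives $b=0$, and then
\eqref{orth} gives $u=0$. So the problem is uniquely solvable. By scaling
and Lemma \ref{l21}(b), the same is true, with bounds independent of
$\ep$, for
\[
\tilde L_j=L_c+\chi(r_j/2r_0)(L-L_c),
\]
provided $r_0$ is small. We now fix $r_0$.

Apply this to $\chi_ju$, and apply Proposition \ref{pB} to
$(1-\sum\chi_j)u$. Using Lemma \ref{l21}(b) again, we find
\begin{equation}\label{semi}
\|u\|_*+\ep^6|b|\le C\|f\|_{**}+C\|u\|_{C^{3,1/2}(r_0\le r\le2r_0)}.
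\end{equation}
If the lemma were false, there would be a sequence $\ep\to0$, with $Z$
convergent, along which $\|u\|_*+\ep^6|b|=1$ and $\|f\|_{**}\to0$. A
subsequence of the $u$ converges in $C^4_{loc}$, away from the limit
points $z_j$, to a solution of $L_0u=0$ with $u=O(r^{-6}V^{-2})$. A
singularity of order $r^{-6}$ is removable in dimension nine. So the
limit is zero by Proposition \ref{pB}, which contradicts \eqref{semi}.
\end{proof}

\begin{proposition}\label{p32}
For each admissible $f$ with $\|f\|_{**}<\infty$ there is a unique pair
$(u,b)$ as in Lemma \ref{l31}.
\end{proposition}

\begin{proof}
Solve $\tilde L_ju_j=\chi_jf+T_{b_j}$ with \eqref{orth}, and put
$u'=\sum\chi_ju_j$. Then $f'=f+T_b-Lu'$ vanishes for $r\le r_0$, and
$\|f'\|_{**}\le C\|f\|_{**}$. Let $u''$ be the solution of $L_0u''=f'$
given by Proposition \ref{pB}. It is bounded by $C\|f\|_{**}V^{-2}$, also
near the points $z_j$. Hence
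\[
u=u'+\bigl(1-\chi(r/\sqrt\ep)\bigr)u''
\]
satisfies \eqref{orth}, $\|u\|_*\le C\|f\|_{**}$ and
$\|Lu-f-T_b\|_{**}\le C\ep^3\|f\|_{**}$. Iteration gives an exact
solution. Uniqueness follows from Lemma \ref{l31}.
\end{proof}

\begin{proposition}\label{p33}
For small $\ep$ there is a unique pair $(u,b)$, with $u$ admissible, such
that \eqref{orth} holds, $\|u\|_*\le\ep^{13/2}$ and
\[
\E(u)=T_b .
\]
It satisfies $\|u\|_*\le C\ep^7$. The map $Z\mapsto b(Z)$ is continuous.
It is equivariant under $O(6)$ and under permutations of equal weights.
\end{proposition}

\begin{proof}
Write the equation as $Lu=-\E(0)-Q(u)+T_b$. By Lemmas \ref{l21} and
\ref{l31} and Proposition \ref{p32}, this is a fixed point problem for a
contraction of the ball $\|u\|_*\le\ep^{13/2}$, with Lipschitz constant
$O(\ep^{1/2})$. This gives existence, uniqueness and the bound.

Fix $\ep$ and let $Z^i\to Z$. The corresponding solutions subconverge in
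$C^4_{loc}$, where core coordinates are used near the horizons. The limit
solves the problem for $Z$ and has norm at most $C\ep^7$, so it is the
unique solution. Thus $b$ is continuous. Equivariance also follows from
uniqueness, when $\gamma\in O(6)$ acts by
$(g,F)\mapsto(\gamma_*g,\det\gamma\cdot\gamma_*F)$.
\end{proof}

\section{Proof of the main results}

From now on $(u,b)$ is the pair given by Proposition \ref{p33}. We first
show that it suffices to find a zero of $b$.

\begin{lemma}\label{l41}
If $\ep$ is small and $b(Z)=0$, then $\xi=0$ and $(g,F)$ solves
\eqref{E}.
\end{lemma}

\begin{proof}
Put $\omega=r^{-2}V^{-2}$. We have $g=g_j+O(\ep)$ for $r_j\le\sqrt\ep$,
and $g=g_0+O(\ep V^{-2})$ for $r\ge\sqrt\ep$. Hence
\begin{equation}\label{ricb}
\Ric_g\le(4+C\ep\omega)g .
\end{equation}
By \eqref{barrier}, the function $w_0=C_0V^{-2}+\sum\chi_jr_j^{-6}$
satisfies $(-\Delta_{g_0}-4)w_0\ge c\omega w_0$ with $c>0$, if $C_0$ is
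large. Let $w$ be obtained from $w_0$ by replacing $r_j^{-6}$ with
$(\ep_j\sigma)^{-6}$, and $V^{-2}$ with $1+\eta_j(V^{-2}-1)$, in the
$j$-th ball. Then $w$ is positive and smooth at the horizons. With a
smaller $c$,
\[
(-\Delta_g-4)w\ge c\omega w .
\]
For $r\ge\sqrt\ep$ this follows from the inequality for $w_0$, and for
$r\le\sqrt\ep$ from \eqref{barc}. Consequently
$\int|\nabla\phi|^2\ge\int(4+c\omega)\phi^2$ for static functions $\phi$
that vanish for large $\rho$. By Kato's inequality and \eqref{ricb},
\begin{equation}\label{coer}
\int|\nabla X|^2-\Ric_g(X,X)\ge\frac c2\int\omega|X|^2
\end{equation}
for admissible vector fields $X$ that vanish for large $\rho$.

Let $J=d_g^*F$. Then $d_g^*J=0$, and $\E_2=0$ says that
$J=\iota_\xi F-d\zeta$. The tensor $F^2-\frac12|F|^2g$ is trace-free, and
since $dF=0$ its divergence is $-\langle J,\iota_{\,\cdot\,}F\rangle$.
Applying $\beta_g$ to $\E_1=0$ therefore gives
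\[
\nabla^*\nabla\xi-\Ric_g\xi+16\langle J,\iota_{\,\cdot\,}F\rangle^\sharp=0 .
\]
Pair this with $\psi^2\xi$, where $\psi=\chi(\rho/\Lambda)$ and $\Lambda$
is large. As $J$ is coclosed,
\[
\int\psi^2\langle J,\iota_\xi F\rangle
=\int\psi^2|J|^2-2\psi\langle J,d\psi\wedge\zeta\rangle
\ge\int\tfrac12\psi^2|J|^2-2|d\psi|^2|\zeta|^2 .
\]
Using \eqref{coer} with $X=\psi\xi$, we obtain
\[
\int\psi^2\Bigl(\frac c2\,\omega|\xi|^2+8|J|^2\Bigr)
\le\int|d\psi|^2\bigl(|\xi|^2+32|\zeta|^2\bigr).
\]
Both $\xi$ and $\zeta$ are $O(V^{-2})$, and the volume element is
$O(V^4)d\rho$. So the right side is $O(1/\Lambda)$, and $\xi=0$, $J=0$.
\end{proof}

If $m=1$, then $b_1$ is fixed by the stabilizer $O(5)$ of $z_1$, so
$b=0$. Thus we already have a solution of \eqref{E} with one core. Its
far field defines the Green function.

\begin{lemma}\label{l42}
Let $m=1$ and $z_1=z$. As $\ep\to0$, $\ep_1^{-7}(g-g_0,a)$ converges in
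$C^4_{loc}$ away from $z$ to the unique admissible field $G_z$ with
\begin{equation}\label{Gz}
L_0G_z=0\ \text{ away from }z,\qquad
G_z=(\chi_1r^{-7}S,0)+O(r^{-6}V^{-2}).
\end{equation}
Away from $z$, $G_z$ also solves the linearization of \eqref{E} at
$(g_0,\nu)$.
\end{lemma}

\begin{proof}
We have $\ep_1^{-7}(\bar g-g_0)\to\chi_1r^{-7}S$ and $\|u\|_*\le C\ep^7$.
On compact sets away from $z$, the choice of $\xi_0$ turns $\E(u)=0$ into
$L_0(g-g_0,a)=O(\ep^{14})$. So every subsequential limit satisfies
\eqref{Gz}. The difference of two solutions of \eqref{Gz} has a removable
singularity, and it vanishes by Proposition \ref{pB}. The last assertion
follows from Lemma \ref{l41}.
\end{proof}

Note that \eqref{Gz} does not depend on $r_0$. Using the metric component
of $G_{z'}$, we define
\begin{equation}\label{green}
\mathcal G(z,z')=-G_{z'}(\partial_\tau,\partial_\tau)\big|_z .
\end{equation}
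This function is smooth for $z\ne z'$. It is $O(6)$-invariant, so it
depends only on the distance $d$ from $z$ to $z'$. By \eqref{Gz},
\begin{equation}\label{sing}
\mathcal G=d^{-7}+O(d^{-6}),\qquad
\partial_d\mathcal G=-7d^{-8}+O(d^{-7}).
\end{equation}

\begin{lemma}\label{l43}
Uniformly in $Z$,
\[
c_*\,b_j(Z)=4|S^8|\,\mu_j^{-6/7}\ep^8
\bigl(\nabla_{z_j}\mathcal W(Z)+o(1)\bigr).
\]
\end{lemma}

\begin{proof}
Let $u^i=(k^i,a^i)$ be the correction for the problem with the single
core $(z_i,\mu_i)$, and put
\[
\hat u=\sum_i\Bigl(\prod_{l\ne i}\eta_l\Bigr)u^i .
\]
In the $j$-th ball, $\hat u=u^j+\eta_jh$ with $h=\sum_{i\ne j}u^i$. In
particular $\hat u$ satisfies \eqref{orth}. By Lemma \ref{l42},
\begin{equation}\label{hlim}
\ep^{-7}h-\sum_{i\ne j}\mu_iG_{z_i}\to0\quad\text{in $C^4$ near }z_j .
\end{equation}

\emph{Step 1. Comparison with $\hat u$.}
Each $u^i$ solves its own equation, so only cross terms remain in
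$\E(\hat u)$. Outside the balls they are $O(\ep^{14}V^{-4})$. In the
$j$-th ball, $h=O(\ep^7)$. For $r\ge2\ep_j$ the data \eqref{approx} and
$u^j$ deviate from the background by $O(\ep^7r^{-7})$ in scaled norms, so
$\E(\hat u)=O(\ep^{14}r^{-9})$. For $r\le2\ep_j$ the same bound holds
because $\E(u^j)=0$. Thus $\|\E(\hat u)\|_{**}\le C\ep^{13}$, and Lemmas
\ref{l31} and \ref{l21}(c) give
\begin{equation}\label{close}
\|u-\hat u\|_*\le C\ep^{13}.
\end{equation}

From now on we work in core units at $z_j$, on $|y|\le2\Lambda$, where
$\Lambda=\ep^{-1/2}$. There $\bar g=g_c+O(\ep^2|y|^2)$, $\bar F=O(\ep)$
and $u^j=O(\ep|y|^{-6})$. By \eqref{close}, the difference
$\tilde u=(\tilde k,\tilde a)=u-u^j$ satisfies
\begin{equation}\label{ut}
\tilde u=\eta_jh+O(\ep^7|y|^{-6}),\qquad
d\tilde a=O(\ep^8+\ep^7|y|^{-7}).
\end{equation}

\emph{Step 2. On compact subsets of $M_c$, $\ep^{-1}k^j\to0$ and
$\ep^{-7}d\tilde a\to0$ in $C^2$.}
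By Lemma \ref{l21}, $\Delta_Lk^j=O(\ep^2)$ on compact sets. Any limit of
$\ep^{-1}k^j$ is thus a decaying element of the kernel of $\Delta_L$ that
satisfies \eqref{orth}, so it is zero. Next, $\E_2(u)-\E_2(u^j)=0$ gives
$\Delta_L\tilde a=O(\ep^8)$ on compact sets. By \eqref{ut}, any limit of
$\ep^{-7}d\tilde a$ is a decaying harmonic five-form. It vanishes by
Proposition \ref{pA}.

\emph{Step 3. Projection onto the kernel.}
Subtract $\E_1(u^j)=0$ from $\E_1(u)=\chi_cK_{b_j}$. The gauge field of
$u^j$ is zero by Lemma \ref{l41}, so the gauge field $\xi$ of $u$ is
linear in $\tilde u$. We get
\begin{gather*}
\chi_cK_{b_j}=2D\Ric_{g_c}(\tilde k)-\Lie_\xi g_c+\mathcal R,\\
|\mathcal R|\le C\ep^9+C\ep|d\tilde a|
+C\ep^7\sum_{l=0}^2|y|^{l-2}|\nabla^lk^j| .
\end{gather*}
Pair this with $\chi(|y|/\Lambda)K_e$, and recall that $K_e=O(|y|^{-8})$.
The contribution of $\mathcal R$ is $O(\ep^9\Lambda)+o(\ep^8)$, by
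\eqref{ut}, Step 2 and dominated convergence.

Since $\dv K_e=0$, the term $\Lie_\xi g_c$ contributes at most
$C\sup|\xi|$, taken over the annulus $\Lambda\le|y|\le2\Lambda$. By Lemma
\ref{l41}, applied to each $u^i$, the gauge field of $h$ with respect to
$(g_0,\nu)$ is zero. On the annulus $\bar F=\nu$ and
$\bar g=g_0+O(\Lambda^{-7})$. With \eqref{ut} this gives
$\xi=O(\ep^7\Lambda^{-7})=o(\ep^8)$ there.

Taylor's formula for the metric part of $h$ gives
\[
\tilde k=\eta_j(h_0+h_1)+k',\qquad k'=O(\ep^9|y|^2+\ep^7|y|^{-6}),
\]
where $h_0$ has constant components and $h_1=O(\ep^8|y|)$ has linear
ones. By \eqref{DRic} and $\Delta_LK_e=0$, $\dv K_e=0$, integration by
parts moves the contribution of $k'$ to the annulus. It is at most
$C\Lambda^{-1}(\ep^9\Lambda^2+\ep^7\Lambda^{-6})=o(\ep^8)$. The tensor
$\eta_jh_0$ is even under $y\mapsto-y$ and $K_e$ is odd, so $h_0$
contributes nothing. Lemma \ref{lA} applies to $h_1$, and we arrive at
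\[
c_*\langle b_j,e\rangle=-4|S^8|\,\partial_e(h_1)_{\tau\tau}+o(\ep^8).
\]
By \eqref{hlim} and \eqref{green},
\[
-\partial_e(h_1)_{\tau\tau}=\ep_j\ep^7\sum_{i\ne j}\mu_i
\langle\nabla_{z_j}\mathcal G(z_j,z_i),e\rangle+o(\ep^8),
\]
and the lemma follows.
\end{proof}

\begin{lemma}\label{l44}
If $b(Z)=0$, then the limit \eqref{mass} exists and satisfies
{\rm(iii)}.
\end{lemma}

\begin{proof}
We work in $\{\rho\ge1\}$, where $u=O(\ep^7V^{-2})$. By symmetry
$g=N^2d\tau^2+R^2g_{S^3}+g_6$, and $F$ has no components along $\tau$ or
$S^3$. In these directions \eqref{E} reads
\[
\Delta_g\log N=4|F|^2,\qquad \Delta_g\log R=4|F|^2+2R^{-2}.
\]
So $\Theta=\log N-\frac12\log(1+R^2)$ satisfies
\begin{equation}\label{Theta}
\Delta_g\Theta=\frac{4|F|^2-2}{1+R^2}-\frac{2|\nabla R|^2}{(1+R^2)^2}.
\end{equation}
Both $\Theta$ and the right side vanish on the background. Hence
$\Theta=O(\ep^7V^{-2})$ and $\Delta_{g_0}\Theta=O(\ep^7V^{-4})$.
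Comparison with $V^{-3}$, using \eqref{barrier}, gives
$\Theta=O(\ep^7V^{-3})$.

Let $[\,\cdot\,]$ denote the average over $SO(6)$. Then
$L_0[u]=O(\ep^{14}V^{-4})$. On $SO(6)$-invariant fields, the operator
$\mathcal M$ of \eqref{M} is diagonalizable with eigenvalues $-2,8,32$.
By \eqref{barrier}, $(-\Delta-2)V^{-\delta}\ge V^{-\delta}$ for
$\delta=1,3$. Compare each eigencomponent with
$C\ep^7V^{-3}+tV^{-1}$, using Kato's inequality, and let $t\downarrow0$.
This gives $[u]=O(\ep^7V^{-3})$.

The part of the right side of \eqref{Theta} that is linear in $u$
commutes with averaging. Therefore
$\Delta_{g_0}[\Theta]=O(\ep^7V^{-5})$. This is an ordinary differential
equation in $\rho$, and integration gives a number $\mm=O(\ep^7)$ with
\begin{equation}\label{Thexp}
[\Theta]=-\tfrac12\mm V^{-4}+O(\ep^7V^{-5}).
\end{equation}
Since $1+R^2-N^2=(1+R^2)(1-e^{2\Theta})$, this number is the limit
\eqref{mass}. By \eqref{close} and Lemma \ref{l42},
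$\ep^{-7}[u]\to(\sum\mu_j)[G_z]$ locally. As \eqref{Thexp} is uniform in
$\ep$, it remains to compute the first variation $\dot\Theta$ of $\Theta$
along $[G_z]$.

For $\rho>0$ we have $[G_z]=(k_H+\phi g_S,0)$, where $k_H$ is a tensor on
$\HH^5$. The linearization of \eqref{E} reads
\[
\Delta\phi=32\phi,\qquad
D\Ric_{g_H}(k_H)-\tfrac52\nabla^2\phi=-4k_H+20\phi g_H .
\]
It follows that $\kappa=k_H+\frac53\phi g_H$ solves
$D\Ric_{g_H}(\kappa)=-4\kappa$. By the linearized Birkhoff theorem,
$\kappa$ is, up to a radial change of coordinates, a variation of $\mm$
in \eqref{SAdS} plus a rescaling of time. Let the indices $0$ and $1$
refer to unit vectors along $\tau$ and $S^3$. Then
\[
\dot\Theta+\tfrac56\phi V^{-2}
=\tfrac12(\kappa_{00}-\tanh^2\!\rho\;\kappa_{11})
=c_1-\frac{c_2}{2V^2\sinh^2\rho}.
\]
Since $[G_z]=O(V^{-3})$, we have $c_1=0$ and
$\ep^{-7}\mm\to c_2\sum\mu_j$. As $\rho\to0$,
\[
\rho^2[r^{-7}]\to\frac{|S^4|}{|S^5|}\int_0^\infty
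\frac{t^4\,dt}{(1+t^2)^{7/2}}=\frac8{15\pi},\qquad \rho^2[r^{-6}]\to0 .
\]
So \eqref{Gz} gives
$c_2=\frac8{15\pi}\bigl(1-\frac53\cdot\frac17\bigr)=\frac{128}{315\pi}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
By Proposition \ref{p33}, $(\mu_j^{6/7}b_j(Z))_j$ is a continuous field
on $\overline{\mathcal D}$, tangent to $\mathcal C_\Gamma$. By Lemma
\ref{l43}, a positive multiple of it converges uniformly to
$\nabla\mathcal W$. Hence $b(Z_\ep)=0$ for some $Z_\ep\in\mathcal D$. By
Lemma \ref{l41}, $g=N^2d\tau^2+g_\Sigma$ and $F$ solve \eqref{E}. They
are smooth, because $\E(u)=0$ is an elliptic system. Put
\[
\mathbf g=-N^2dt^2+g_\Sigma,\qquad F_5=4(F+*F).
\]
The static equations \eqref{E} are the same in both signatures. Thus
$F_5$ is closed and self-dual. In Lorentzian signature
$|\iota_X{*F}|^2=|\iota_XF|^2-|X|^2|F|^2$. The product
$\langle\iota_XF,\iota_X{*F}\rangle$ is dual, up to sign, to
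$X^\flat\wedge\iota_XF\wedge F$. This vanishes, since the nine-form
$\iota_XF\wedge F$ involves only six covectors. Hence $E_1=0$ is the
first equation of \eqref{IIB}.

Near a horizon $(\bar g,\bar F,\xi_0)=(g_j,0,0)$, so the elliptic system
$\E(u)=0$ is analytic there. By \cite{Mo}, $u$ is analytic on $M_c$ near
the horizon. Let $w=N_ce^{7i\tau/(2\ep_j)}$. Static analytic symmetric
two-tensors and forms are built from $dw\,d\bar w$, $d|w|^2$ and tensors
on $S^8$, with coefficients analytic in $|w|^2$ and on $S^8$. Replacing
$(w,\bar w)$ by the Kruskal coordinates $N_ce^{\pm7t/(2\ep_j)}$ extends
$(\mathbf g,F_5)$ analytically through a bifurcate Killing horizon with
surface gravity $7/(2\ep_j)$. The equations persist by analyticity.

The rest of (i) and (ii) follows from $\|u\|_*\le C\ep^7$ and the
exactness of $F-\nu$. Property (iii) is Lemma \ref{l44}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
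For $m=1$ take $\Gamma=O(5)$. For $m\ge2$ write $\R^6=\R^2\oplus\R^4$,
and let $\Gamma$ be the product of the dihedral group of the polygon with
the orthogonal group of $\R^4$. The stabilizer of $z_j$ fixes no nonzero
tangent vector. So $Z$ is an isolated point of $\mathcal C_\Gamma$, and
$\mathcal D=\{Z\}$ is stable. The solution is $\Gamma$-invariant by
uniqueness.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th3}]
Let $\Gamma$ be generated by a reflection of $\R^2$ and the orthogonal
group of $\R^4$. The configurations
\[
z_j^\pm=(\cos\theta_j,\pm\sin\theta_j,0),\qquad
0<\theta_1<\dots<\theta_n<\pi,
\]
where $z_j^\pm$ has weight $\mu_j$, form a component of
$\mathcal C_\Gamma$. It is an open simplex, and $\mathcal W\to+\infty$ at
its boundary by \eqref{sing}.

There are no critical points near the boundary. Indeed, along a sequence
that converges to a boundary point, at least two points have the same
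limit. Among the points with this limit take an outermost one. By
\eqref{sing}, the others contribute unbounded terms of one sign to its
gradient, while the remaining terms are bounded.

So for large $c$ the set $\{\mathcal W\le c\}$ is a compact manifold with
boundary and a deformation retract of the simplex. On its boundary
$\nabla\mathcal W$ points outward. By the Poincar\'e--Hopf theorem,
$\mathcal D=\{\mathcal W<c\}$ is stable.
\end{proof}

\appendix

\section{The model operators}

We begin with the core. The absence of static perturbations of the
Schwarzschild metric is known from mode analysis \cite{IK}. We need a
version in harmonic gauge, and we prove it directly by linearizing
Israel's argument \cite{Is}. Let $C^l_\delta$ be the space of static
fields on $M_c$ with $\sup\sigma^\delta|u|_l<\infty$, where the local
norms are taken at scale $\sigma$.

\begin{proposition}\label{pA}
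Let $0<\delta<7$. Then $\Delta_L:C^{l+2}_\delta\to C^l_{\delta+2}$ is
Fredholm of index zero. It is injective on forms of degree four and five.
Its kernel on symmetric two-tensors is $\{K_e:e\in\R^9\}$, where $K_e$ is
analytic, trace-free, divergence-free, linear and $O(9)$-equivariant in
$e$. With $\hat y=y/|y|$,
\begin{equation}\label{K}
K_e=|y|^{-8}\Bigl(\tfrac72\langle e,\hat y\rangle d\tau^2
+\langle e,dy\rangle\langle\hat y,dy\rangle
-\tfrac12\langle e,\hat y\rangle|dy|^2\Bigr)+O(|y|^{-17/2}).
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1. The index.} A direct computation gives
\begin{equation}\label{barc}
-\Delta_{g_c}\sigma^{-\delta}
=\delta(7-\delta)\sigma^{-\delta-2}+\delta^2\sigma^{-\delta-9}.
\end{equation}
By Kato's inequality, the maximum principle, exhaustion and Schauder
estimates, $\nabla^*\nabla:C^{l+2}_\delta\to C^l_{\delta+2}$ is an
isomorphism. The curvature is $O(\sigma^{-9})$, so $\Delta_L$ is a
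compact perturbation of it. For the same reason, every element of the
kernel is $O(\sigma^{-6})$ with all derivatives.

\emph{Step 2. Forms.} A form $a$ of degree $p\in\{4,5\}$ in the kernel is
closed and coclosed, by integration by parts. Radial integration from
infinity gives a primitive of size $O(\sigma^{-5})$ outside a compact
set. As $H^p_c(\R^2\times S^8)=0$, there is a global primitive of this
size. Another integration by parts gives $\int|a|^2=0$.

\emph{Step 3. The tensors $K_e$.} On static functions, $\Delta_{g_c}$ is
a multiple of the Euclidean operator $\dv(N_c\Psi^2\nabla)$, and
$N_c\Psi^2=1-|y|^{-14}/16$. By Step 1 there is a unique harmonic function
$\varphi_e=\langle e,y\rangle+O(|y|^{-13/2})$. Put
$K_e=\nabla^2\varphi_e$. Since $g_c$ is Ricci-flat, $K_e$ is trace-free
and divergence-free, and $\Delta_LK_e=0$. The Christoffel symbols of
$g_e+|y|^{-7}S$ give \eqref{K}.

\emph{Step 4. Every $k$ in the kernel is a Lie derivative.} The one-form
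$\beta k$ is harmonic and decays, so it is zero. By \eqref{DRic}, the
metrics $g_c+tk=N_t^2d\tau^2+\gamma_t$ satisfy the static equations
$N\Ric_\gamma=\nabla^2N$, $\Delta_\gamma N=0$ up to $O(t^2)$.

On any bounded region, and for small $t$, use $N=N_t$ as a coordinate and
transport the angles from the horizon along $\nabla N_t$. Then
$\gamma_t=W^{-2}dN^2+q$, where $W=|\nabla N_t|$ and $q$ is a metric on
$S^8$. This changes $k$ by a Lie derivative along a field that is smooth
up to $\{N=0\}$ and tangent to it. Let $A$ and $H$ be the second
fundamental form and the mean curvature of the level sets. Up to
$O(t^2)$, the equation $\Delta_\gamma N=0$ gives $H=-W_N$. The Riccati
equation then becomes, for $f=W^{7/8}$,
\[
f_{NN}-\frac{f_N}N=\frac78W^{-1/8}
\bigl(\Delta_qW^{-1}+W^{-1}|\mathring A|^2\bigr).
\]
At $t=0$ we have $\mathring A=0$ and $f=(7/2)^{7/8}(1-N^2)$. So the
$t$-derivative $\dot f$ at $t=0$ solves
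\[
\dot f_{NN}-\dot f_N/N+W^{-2}\Delta_q\dot f=0,\qquad 0<N<1 .
\]
Smoothness of $g_c+tk$ on $M_c$ forces $W=7/2$ at $N=0$, so $\dot f=0$
there. Moreover, $\dot f$ is the variation of
$|\nabla N_t|^{7/8}-(7/2)^{7/8}(1-N_t^2)$. This scalar vanishes at $t=0$,
so its variation can be computed in the original coordinates, where it is
$O(\sigma^{-6})$. The maximum principle gives $\dot f=0$. Hence
$\dot W=\dot H=0$.

Write $\dot q=\sigma^2\psi$, and let $\hat g$ be the unit round metric.
As $\dot H=0$, the tensor $\psi_N$ is trace-free. By the Codazzi equation
$\dv A-dH=N^{-1}dW|_{TS^8}$, it is also divergence-free. Decompose
$\psi|_{N=0}$ into a transverse trace-free part, a Lie derivative of
$\hat g$, and $\phi\hat g$. By the Gauss equation the scalar curvature of
$q$ has zero variation. Thus $\hat\Delta\phi+8\phi=0$, and
$\phi\hat g=-\hat\nabla^2\phi$ is a Lie derivative too. After a change of
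angles that does not depend on $N$, the tensor $\psi$ is transverse and
trace-free for all $N$.

Lie derivatives of $g_c$ have no such part on the spheres. So $\psi$ is
the transverse trace-free part of $\sigma^{-2}k|_{TS^8}$, and
$I=\int_{S^8}|\psi|^2$ tends to zero at infinity. Let a prime denote the
derivative with respect to the distance $s$ from the horizon. The
tangential Einstein equations give
\[
(N\sigma^8\psi')'=N\sigma^6(\hat\nabla^*\hat\nabla+2)\psi .
\]
Hence $N\sigma^8I'$ is nondecreasing, and it vanishes at $s=0$. So $I$ is
nondecreasing, and $\psi=0$. We conclude that $k=\Lie_Xg_c$, where $X$ is
static and locally Lipschitz on $M_c$.

\emph{Step 5. Identification of $X$.} From $\beta k=0$ we get
$\nabla^*\nabla X=0$ weakly, so $X$ is smooth. Write
$X=X^s\partial_s+X^T$. The $ss$-component of $\Lie_Xg_c=O(\sigma^{-6})$
shows that $X^s$ and its angular derivatives are bounded. The mixed
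components give $\partial_sX^T=O(\sigma^{-2})$ in $C^1(S^8)$, so
$X^T=X^\infty+O(\sigma^{-1})$. The tangential components show that
$X^\infty$ is a rotation, which we subtract. Then $|X|$ is bounded. The
Cartesian components of $X$ have Euclidean Laplacian $O(|y|^{-9})$, so
$X$ tends to a constant vector $e$. The maximum principle gives
$X=\nabla\varphi_e$, that is, $k=2K_e$.
\end{proof}

\begin{lemma}\label{lA}
Let $h$ be a static symmetric tensor whose components are linear in $y$,
and let $\eta=1-\chi(|y|)$. Then
\[
\int_{M_c}\langle2D\Ric_{g_c}(\eta h),K_e\rangle
=-4|S^8|\,\partial_eh_{\tau\tau},
\]
and the integral converges absolutely.
\end{lemma}

\begin{proof}
The integrand is $O(|y|^{-16})$. Let $K^0$ be the leading term in
\eqref{K}. It is homogeneous of degree $-8$, and $h$ is homogeneous of
degree $1$. By \eqref{DRic} and Green's formula, the integral equals
\[
\int_{S^8}\bigl(-9\langle h,K^0\rangle
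+2K^0(\hat y,\beta_{g_e}h)\bigr).
\]Let $h_{aa}$ be the spatial trace. On the unit sphere
$2K^0(\hat y,\cdot)=e$, so the second term is
\[
(\dv h)(e)-\tfrac12\partial_e(h_{\tau\tau}+h_{aa}).
\]
The mean of $\hat y_a\hat y_b$ is $\delta_{ab}/9$. Hence the mean of
$9\langle h,K^0\rangle$ is
\[
\tfrac72\partial_eh_{\tau\tau}+(\dv h)(e)-\tfrac12\partial_eh_{aa}.
\]
The difference is $-4\partial_eh_{\tau\tau}$.
\end{proof}

We turn to the background. On $\HH^5$, with
$g_H=V^2d\tau^2+g_{\HH^4}$, we have
\begin{equation}\label{barrier}
-\Delta V^{-\delta}=\delta(4-\delta)V^{-\delta}+\delta^2V^{-\delta-2}.
\end{equation}

\begin{proposition}\label{pB}
Let $f$ be admissible on $\HH^5\times S^5$ with $\sup V^4|f|_2<\infty$,
where the local norms are taken at unit scale. Then $L_0u=f$ has exactly
one admissible solution $u=O(V^{-2})$, and
$\sup V^2|u|_4\le C\sup V^4|f|_2$.
\end{proposition}

\begin{proof}
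\emph{Step 1. The form of $L_0$.} Let $\theta^i$ be an orthonormal
coframe on $\HH^5$. Split $k$ into three parts: $k^\circ+\frac15pg_H$ on
$\HH^5$, with $k^\circ$ trace-free; $k_S$ on $S^5$, with trace $s$; and
the mixed components $k_i$, which are vector fields on $S^5$. Put
$\alpha_i=\iota_{k_i}\nu$. Write
$a=\iota_v\nu+\sum\theta^i\wedge B_i$, where $v$ is tangent to $S^5$ and
the $B_i$ are three-forms on $S^5$. An admissible four-form has no other
components. The variation of $\xi$ is $\beta k-16v$.

In the next formulas $d$, $d^*$, $\dv$, $\nabla s$ and $\Lie_vg_S$ are
taken on $S^5$. The variation of $|F|^2$ is $2\dv v-s$. The variation of
$F^2$ is zero on $\HH^5$ and equals $k_S+(2\dv v-s)g_S$ on $S^5$. Its
mixed components, contracted with $\nu$, are
$\iota_{\nabla_iv}\nu-dB_i$. The variation of $E_2$ with respect to the
metric is
\[
\iota_{\beta k}\nu+\iota_{\nabla s-\dv k_S}\nu
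+\sum\theta^i\wedge d^*\alpha_i .
\]
In $L_0$ the terms $\nabla_iv$ and $\iota_{\beta k}\nu$ cancel against
the gauge terms. Let $D$ be the Lichnerowicz Laplacian of $S^5$. We
obtain $L_0=\nabla_H^*\nabla_H+\mathcal M$, where the components of
$\mathcal Mu$ are
\begin{equation}\label{M}
\begin{aligned}
k^\circ&:\ (D-2)k^\circ,\\
p&:\ (D+8)p+40(2\dv v-s),\\
k_S&:\ (D-8)k_S+8(s-2\dv v)g_S+16\Lie_vg_S,\\
v&:\ (D+16)v+\nabla s-\dv k_S,\\
\alpha_i&:\ (D+4)\alpha_i+16\,dB_i,\\
B_i&:\ (D-4)B_i+d^*\alpha_i .
\end{aligned}
\end{equation}

\emph{Step 2. The eigenvalues of $\mathcal M$ are real and at least $-4$,
and $-4$ is semisimple.} This is clear for $k^\circ$.

On the pairs $(\alpha_i,B_i)$, $\mathcal M$ is symmetric for the norm
$\int|\alpha|^2+16|B|^2$. Coclosed $\alpha$ and closed $B$ are uncoupled.
An exact $\alpha$ with $D\alpha=\lambda\alpha$ has
$\lambda=(\ell+1)(\ell+3)$, $\ell\ge1$, and is coupled to $d^*\alpha$.
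The resulting eigenvalues are
\[
\lambda\pm4\sqrt{\lambda+1}\ \ge\ \ell^2-5\ \ge\ -4 .
\]

There remain the fields $(p,k_S,v)$. On transverse trace-free $k_S$ we
have $\mathcal M=D-8\ge2$. Next let $k_S=x\Lie_Xg_S$ and $v=x'X$, where
$\dv X=0$ and $DX=\lambda X$, so that $\lambda\ge8$. Then $\mathcal M$
acts on $(x,x')$ by
\[
\begin{pmatrix}\lambda-8&16\\ \lambda-8&\lambda+16\end{pmatrix},
\qquad\text{with eigenvalues }\lambda+4\pm4\sqrt{\lambda+1}\ge0 .
\]
Finally let $Y$ be a spherical harmonic with eigenvalue
$\lambda=\ell(\ell+4)$, and put
\[
k_S=x\Lie_{\nabla Y}g_S+\phi Yg_S,\qquad v=(x+\psi)\nabla Y,\qquad
p=x'Y .
\]
Then $\mathcal M$ acts on $(\phi,\psi,x,x')$ by
\[
\begin{pmatrix}
\lambda+32&16\lambda&0&0\\
4&\lambda&0&0\\
0&16&\lambda+8&0\\
-200&-80\lambda&0&\lambda+8
\end{pmatrix}.
\]
The eigenvalues are $\ell(\ell-4)$ and $(\ell+4)(\ell+8)$, in agreement
with \cite{KRN}, together with $\lambda+8$. The value $-4$ occurs only
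for $\ell=2$, and is then simple. For the lowest harmonics these
parametrizations are redundant, which can only remove eigenvalues.

\emph{Step 3. A Kato inequality.} The operator $\mathcal M$ preserves the
eigenspaces of $D$, and $\mathcal M-D$ has order one. Hence
$\langle\mathcal Mu,u\rangle_{L^2(S^5)}\ge0$ on all but finitely many of
these eigenspaces. On the others, Step 2 and the Jordan form provide an
inner product in which the quadratic form of $\mathcal M+4$ is
nonnegative. Treating the three blocks separately, we get a Hilbert norm
$|\cdot|_{\mathcal H}$ that is equivalent to the $L^2(S^5)$ norm, is
parallel along $\HH^5$, and satisfies
$\langle\mathcal Mu,u\rangle_{\mathcal H}\ge-4|u|_{\mathcal H}^2$.
Therefore, weakly on $\HH^5$,
\begin{equation}\label{kato}
(-\Delta-4)|u|_{\mathcal H}\le|L_0u|_{\mathcal H}.
\end{equation}

\emph{Step 4. Existence and uniqueness.} By \eqref{barrier}, $V^{-2}$ is
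a positive strict supersolution of $-\Delta-4$. Make $\tau$ periodic. By
\eqref{kato}, the Dirichlet problem for $L_0$ on $\{\rho<\Lambda\}$ has
trivial kernel. It has index zero, so it is uniquely solvable, and the
solution with right side $f$ is admissible. By comparison,
\[
|u|_{\mathcal H}\le\tfrac14V^{-2}\sup V^4|f|_{\mathcal H}.
\]
Interior estimates let us take $\Lambda\to\infty$, and they give the
stated bound.

Suppose now that $L_0u=0$ and $u=O(V^{-2})$. Test \eqref{kato} with
$\psi^2|u|_{\mathcal H}$, where $\psi=\chi(\rho/\Lambda)$. Use the
inequality $\int|\nabla\phi|^2\ge\int(4+4V^{-2})\phi^2$, which follows
from \eqref{barrier}. We find
\[
4\int V^{-2}\psi^2|u|_{\mathcal H}^2
\le\int|d\psi|^2|u|_{\mathcal H}^2=O(1/\Lambda),
\]
so $u=0$.
\end{proof}

\end{document}
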